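\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}

\def\e{\varepsilon}
\def\ZZ{\mathbb{Z}}
\def\rr{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\bE{\mathbf{E}}
\def\hE{\widehat{\mathbf{E}}}
\def\ho{\hat\omega}
\def\gc{\nabla_{\!c}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}
\def\cS{\mathcal{S}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\Yp{\mathcal{Y}_{\rm pot}}
\def\one{\mathbf{1}}
\def\Id{\mathrm{Id}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}

\title{Quenched Gaussian fluctuations of anharmonic gradient fields\\
in degenerate random media and on percolation clusters}
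\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract.} We prove a quenched central limit theorem for gradient interface models with non-quadratic random interactions. The environment is stationary and ergodic, the interactions may be degenerate and of infinite range, and convexity is replaced by a bound on the susceptibility. We show that the surface tension is uniformly convex and of class $C^2$, and that almost surely the thermal fluctuations converge to the Gaussian free field whose stiffness is the Hessian of the surface tension along the limit shape. The proof homogenizes a stochastic control problem, for which we establish a dimension-free Polyak--\L ojasiewicz inequality. The result applies on supercritical percolation clusters, to uniformly convex potentials at every temperature and to non-convex potentials at high temperature.
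\bigskip

\section{Introduction}
This paper deals with random fields $\phi:\ZZ^d\to\rr$, $d\ge2$, governed by a Gibbs measure whose energy depends on the increments of $\phi$ and on a frozen environment $\omega$. Such fields describe interfaces in impure media, or the displacements of a disordered network of springs at positive temperature. The model Hamiltonians are
\begin{equation}\label{model1}
\sum_{x,y\in\ZZ^d}v^\omega_{xy}\big(\phi(y)-\phi(x)\big),\qquad
\lambda\, c^\omega(x,y)\le (v^\omega_{xy})''\le\Lambda\, c^\omega(x,y),
\end{equation}
where the conductances $c^\omega$ need not be bounded from above or away from zero, and
\begin{equation}\label{model2}
\beta\sum_{(x,y)\text{ bond of }\cC^\omega}v\big(\phi(y)-\phi(x)\big),
\end{equation}
where $\cC^\omega$ is the infinite cluster of supercritical percolation and $v$ may be non-convex. The field is prescribed outside $\e^{-1}D$, where $D$ is a bounded domain, and we ask for its fluctuations as $\e\to0$ with $\omega$ fixed.

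A formal computation suggests the answer. The probability of a macroscopic profile $u$ should be roughly $\exp(-\e^{-d}\int_D\sigma(\nabla u)\,d\xi)$, where $\sigma$ is a deterministic {\em surface tension}. If we expand to second order at the minimizer $u$, we are led to fluctuations of size $\e^{d/2}$, given by the Gaussian free field of the operator
\begin{equation}\label{operator}
\mathcal L_u=-\operatorname{div}\big(\nabla^2\sigma(\nabla u)\nabla\,\cdot\,\big).
\end{equation}

For translation-invariant interactions much is known. In the uniformly convex case the macroscopic theory is due to Funaki and Spohn \cite{FS} and Deuschel, Giacomin and Ioffe \cite{DGI}. The free field limit was obtained by Naddaf and Spencer \cite{NS}, Giacomin, Olla and Spohn \cite{GOS}, and Miller \cite{Mi}. The $C^2$ regularity of $\sigma$ and the identification of the stiffness with $\nabla^2\sigma$, posed as problems in \cite{GOS,Fu}, were proved by Armstrong and Wu \cite{AW}, and the regularity was extended to $C^{1,1}$ potentials in \cite{AD}. For non-convex potentials phases may coexist \cite{BK}. Strict convexity of $\sigma$ and Gaussian limits are nevertheless known at high temperature \cite{CDM,CD} and at low temperature and small tilt \cite{AKM,AK}, where the stiffness has also been identified \cite{AK}. Gaussian limits at zero tilt for other classes of potentials are proved in \cite{BS,BCS}.

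For random interactions, Cotar and K\"ulske \cite{CK1,CK2} constructed gradient Gibbs measures and proved their uniqueness under uniform convexity. To our knowledge, scaling limits were available only for {\em quadratic} energies. The field is then Gaussian from the start, and the question is one of linear homogenization. The most general result of this kind is due to Andres, Slowik and Sokol \cite{ASS}. It covers percolation clusters, and on the full lattice it requires nearest-neighbour conductances with $c\in L^p$, $c^{-1}\in L^q$ and $1/p+1/q<2/(d-1)$.

Here we settle the anharmonic problem for the energies \eqref{model1} and \eqref{model2}. Theorem \ref{main} states that for almost every $\omega$ the free energy and the profile converge, and that the fluctuations about the thermal mean converge to the free field of \eqref{operator}. Theorem \ref{sigma} states that $\sigma$ is uniformly convex and of class $C^2$. No mixing is assumed. For \eqref{model1} it is enough that
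\begin{equation}\label{first}
\bE\sum_y c(0,y)|y|^2<+\infty,\qquad \bE\, c(0,e_i)^{-1}<+\infty\quad(i=1,\dots,d).
\end{equation}
These are the natural moments, since in a harmonic layered medium the effective coefficients are the arithmetic and harmonic means of $c$. For \eqref{model2} we take an even $v$ with bounded continuous second derivative. We allow every $\beta$ if $v$ is uniformly convex, and all small $\beta$ if it is so only outside a compact set. We do not study the fluctuations of the thermal mean as a function of $\omega$.

The usual route to such results, through the Helffer--Sj\"ostrand equation, rests on ellipticity. We use instead the representation of the Gibbs measure by a stochastic control problem \cite{Fo,BD,Le}, which was brought into field theory in \cite{BG}. As is done in \cite{AD} for the Langevin dynamics, we regard the thermal noise as a part of the environment. Our main observation is that a bound on the susceptibility forces gradient descent for the control problem to converge at a rate independent of the volume, even when the problem is not convex. Each step of the descent involves only local operations and the projection onto the gradients of the {\em harmonic} network, and all of these homogenize.

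The paper is organized as follows. Section \ref{s_set} contains the assumptions and the notion of convergence that we use. In Section \ref{s_comp} we prove a compactness theorem for gradients and deduce the convergence of the projections and of the Gaussian field. Section \ref{s_PL} is devoted to the inequality for the control problem. In Section \ref{s_sigma} we define the surface tension by a cell formula and prove its regularity. The limit theorem is proved in Section \ref{s_hom} and applied to percolation clusters in Section \ref{s_perc}.

\section{Setting of the problem}\label{s_set}
Let $(\Omega,\mathcal F,\mathbf P)$ be a standard probability space with an ergodic measure-preserving action $(\tau_x)_{x\in\ZZ^d}$. A random object on $\ZZ^d$ is {\em stationary} if replacing $\omega$ by $\tau_x\omega$ translates it by $-x$. We consider stationary conductances $c(x,y)=c(y,x)\ge0$, with $c(x,x)=0$ and
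\begin{equation}\label{moment}
\bE\sum_y c(0,y)|y|^2<+\infty .
\end{equation}
A {\em bond} is an ordered pair $(x,y)$ with $c(x,y)>0$. We denote by $\cC$ the set of endpoints of bonds, and suppose that $\theta=\mathbf P(0\in\cC)>0$.

We follow Braides and Piatnitski \cite{BP} in replacing ellipticity by an abstract extension property, and in comparing interactions by counting paths. Path conditions for degenerate conductances also appear in \cite{FHS}.

\begin{definition}\label{coercive}
The network is {\em coercive} if there exist a stationary map $\pi:\ZZ^d\to\cC$, equal to the identity on $\cC$, and a stationary family of finite self-avoiding paths of bonds $\gamma_{x,i}$ from $\pi(x)$ to $\pi(x+e_i)$, such that the number $n(x,y)$ of paths using the bond $(x,y)$ satisfies
\begin{equation}\label{congestion}
\bE\sum_{y:\,c(0,y)>0}\frac{n(0,y)^2}{c(0,y)}<+\infty .
\end{equation}
\end{definition}

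A coercive network is infinite and connected. We set $\mathsf H=\ell^2(\ZZ^d)$ and define the weighted gradient
$$
\gc\phi(x)=\Big(\sqrt{c(x,x+y)}\,\big(\phi(x+y)-\phi(x)\big)\Big)_{y\in\ZZ^d}\in\mathsf H .
$$
For finite $A\subset\ZZ^d$ let $S_A=\{\gc\psi:\psi=0\hbox{ outside }A\cap\cC\}$. This is a subspace of $\ell^2(\ZZ^d;\mathsf H)$ of dimension $\#(A\cap\cC)$.

The potential is a measurable function $V:\Omega\times\mathsf H\to\rr$. We suppose that $V(\omega,\cdot)$ is $C^1$, that its gradient $V'$ is Gateaux differentiable, that $h\mapsto V''(\omega,h)h'$ is continuous for each $h'$, and that
\begin{equation}\label{V}
V(\omega,0)=0,\qquad V'(\omega,0)=0,\qquad \|V''(\omega,h)\|\le\Lambda .
\end{equation}
For $\eta\in\ell^2(\ZZ^d;\mathsf H)$ we write $H(\eta)=\sum_xV(\tau_x\omega,\eta(x))$.

\begin{definition}\label{suscept}
The potential has {\em bounded susceptibility} if there is a constant $C_0$ with the following property. Almost surely, for all finite $A$, all finitely supported $\phi_0$, all $a\ge0$ and all $k\in S_A$, the function
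$$
Y\mapsto\exp\Big(-H(\gc\phi_0+Y)-\frac a2|Y|^2+k\cdot Y\Big)
$$
is integrable on $S_A$, and the probability measure proportional to it has covariance at most $C_0\Id$.
\end{definition}

We will use the Brascamp--Lieb inequality \cite{BL}: if $\nu$ is a probability measure proportional to $e^{-\Phi}$ on a Euclidean space, with $\Phi\in C^2$ and $\Phi''>0$, then
\begin{equation}\label{BL}
\Var_\nu f\le\nu\big[(\Phi'')^{-1}\nabla f\cdot\nabla f\big].
\end{equation}

\begin{remark}\label{examples}\rm
Under \eqref{first} the network is coercive, with $\pi$ the identity and paths of one step. If $V''\ge\lambda\Id$ with $\lambda>0$, then \eqref{BL} gives bounded susceptibility with $C_0=1/\lambda$. This covers \eqref{model1}, for stationary $C^2$ potentials with $v_{xy}(0)=v'_{xy}(0)=0$, upon taking $V(\omega,h)=\sum_{y:\,c(0,y)>0}v^\omega_{0y}(h_y/\sqrt{c(0,y)})$.
\end{remark}

Let $D$ be a bounded open set with Lipschitz boundary, $g\in C^1_c(\rr^d)$ a boundary datum and $F\in C(\overline D)$ an external force. We set $D_\e=\cC\cap\e^{-1}D$ and $g_\e(x)=\e^{-1}g(\e x)$. The {\em Gibbs measure} on the functions $\phi$ equal to $g_\e$ outside $D_\e$ is
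\begin{equation}\label{gibbs}
\mu_\e(d\phi)=\frac1{Z_\e}\exp\Big(-H(\gc\phi)+\sum_{\e x\notin D}V(\tau_x\omega,\gc g_\e(x))+\e\sum_{x\in D_\e}F(\e x)\phi(x)\Big)\prod_{x\in D_\e}d\phi(x).
\end{equation}
The second term in the exponent is a constant, which removes the energy stored outside $D$. We denote by $Z^0_\e$ the value of $Z_\e$ for $V(h)=\frac12|h|^2$ and $g=F=0$.

Until the end of Section \ref{s_hom} we assume \eqref{moment}, \eqref{V}, coerciveness and bounded susceptibility.

\subsection{Notation}
The letter $C$ stands for constants independent of $\e$, and estimates are meant for small $\e$. Points of $\rr^d$ are denoted by $\xi$.

Let $B_s(x,y)$, with $x,y\in\ZZ^d$ and $s\in[0,1]$, be independent standard Brownian motions on their canonical space. We write $\EE$ for the expectation over $B$, and $\EE_s$ for the conditional expectation given $B$ up to time $s$. Shifts act on the index $x$. This action is mixing, so the joint action on $\ho=(\omega,B)$ is ergodic. We write $\hE=\bE\,\EE$. The operator
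\begin{equation}\label{T}
T=\int_0^1\EE_s\,\frac{ds}{2\sqrt{1-s}}\qquad\hbox{satisfies}\qquad T^2=\int_0^1\EE_s\,ds,
\end{equation}
because $\EE_s\EE_t=\EE_{s\wedge t}$. It is a self-adjoint contraction in $L^2$. It preserves boundedness, commutes with shifts, and fixes the functions of $\omega$ alone. It is injective by martingale convergence, and so has dense range.

We set $\cY=L^2(d\ho;\mathsf H)$. For $z\in\rr^d$ and bounded $a=a(\ho)$ we define elements of $\cY$ by
$$
Jz=\big(\sqrt{c(0,y)}\;z\cdot y\big)_y,\qquad \gc a=\big(\sqrt{c(0,y)}\,(a\circ\tau_y-a)\big)_y,\qquad B^R=\big(\one_{|y|\le R}B_1(0,y)\big)_y .
$$
The closure of the set of all $\gc a$ is denoted by $\Yp$. It is invariant under $T$ and $\EE$, and $TJ=J$. An element of $\cY$ is {\em local} if it is bounded and all but finitely many of its coordinates vanish identically.

\subsection{Two-scale convergence}
We use a variant of the stochastic two-scale convergence of \cite{ZP}, which was applied to networks in \cite{Fa,FHS}. In our variant $\omega$ is fixed while $B$ is averaged. By the ergodic theorem, if $a\in L^1(d\ho)$ then for almost all $\omega$
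\begin{equation}\label{ergodic}
\e^d\,\EE\sum_x\varphi(\e x)\,a(\tau_x\ho)\to\hE a\int\varphi\,d\xi
\end{equation}
for all Riemann-integrable $\varphi$ with compact support.

We fix a countable set $\cD\subset\cY$ which contains $0$, the $Je_i$, the $B^R$ with $R\in\mathbb N$, and dense subsets of the local elements, of the gradients $\gc a$ and of $\Yp^\perp$. We take it stable under $T$, $V'$ and $(G,Z)\mapsto V''(G)Z$. Formula \eqref{ergodic} will be applied to countably many variables $a$, none of which depends on $D$, $g$, $F$ or on test functions. From now on $\omega$ is fixed outside the corresponding null set.

Let $\cX=L^2(\rr^d;\cY)$. Let $\cX_\e$ be the Hilbert space of $B$-dependent fields $\eta:\ZZ^d\to\mathsf H$, with $\|\eta\|_\e^2=\e^d\,\EE\sum_x|\eta(x)|^2$. A {\em test field} is a finite sum $G=\sum_j\varphi_jG_j\in\cX$, with $\varphi_j$ as in \eqref{ergodic} and $G_j\in\cD$. We set
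$$
G^\e(x)=\sum_j\varphi_j(\e x)\,G_j(\tau_x\ho).
$$
We call $G$ a {\em step field} if the $\varphi_j$ are characteristic functions of disjoint cubes. Step fields with local $G_j$ are dense in $\cX$. By \eqref{ergodic}, $\langle G^\e,\tilde G^\e\rangle_\e\to\langle G,\tilde G\rangle$ for all test fields.

For $\eta_\e\in\cX_\e$ and $\eta\in\cX$ we write $\eta_\e\rightharpoonup\eta$ if $\|\eta_\e\|_\e$ is bounded and $\langle\eta_\e,G^\e\rangle_\e\to\langle\eta,G\rangle$ for all test fields. We write $\eta_\e\to\eta$ if in addition $\|\eta_\e\|_\e\to\|\eta\|$. In that case $\|\eta_\e-G^\e\|_\e\to\|\eta-G\|$ for all test fields. By density we obtain the following facts.
\begin{itemize}
\item[(W)] Bounded sequences have weakly converging subsequences. If $\eta_\e\rightharpoonup\eta$ and $\zeta_\e\to\zeta$, then $\langle\eta_\e,\zeta_\e\rangle_\e\to\langle\eta,\zeta\rangle$.
\item[(A)] If $\eta^n_\e\to\eta^n$ for each $n$ and $\lim_n\limsup_\e\|\eta_\e-\eta_\e^n\|_\e=0$, then $\eta^n$ converges in $\cX$ to some $\eta$, and $\eta_\e\to\eta$.
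\end{itemize}
In the next lemma $V'$ and $V''$ act site by site, with the environment $\tau_x\omega$ at $x$.

\begin{lemma}\label{local}
If $\eta_\e\to\eta$ and $\zeta_\e\to\zeta$, then
$$
T\eta_\e\to T\eta,\quad V'(\eta_\e)\to V'(\eta),\quad V''(\eta_\e)\zeta_\e\to V''(\eta)\zeta,\quad \e^d\,\EE H(\eta_\e)\to\int\hE V(\eta)\,d\xi .
$$
\end{lemma}

\begin{proof}
The maps $T$ and $V'$ are Lipschitz, and on step fields they commute with $G\mapsto G^\e$. Hence the first two claims follow from (A). The last one then follows from $V(h)=\int_0^1V'(th)\cdot h\,dt$.

For the third claim, by linearity and (A) we may take $\zeta=\one_QZ$, with $Q$ a cube and $Z\in\cD$ local, and $\zeta_\e=\zeta^\e$. For a step field $G$ we have $V''(G^\e)\zeta^\e\to V''(G)\zeta$. For rational $\rho>0$ let
$$
o_\rho(h)=\sup_{|h'-h|<\rho}\big|(V''(\omega,h')-V''(\omega,h))Z\big|.
$$
This quantity is bounded, it tends to $0$ with $\rho$, and $o_\rho(h')\le2o_{2\rho}(h)$ if $|h-h'|<\rho$. By \eqref{ergodic} and Chebyshev's inequality,
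\begin{align*}
\limsup_{\e\to0}\|(V''(\eta_\e)-V''(G^\e))\zeta^\e\|_\e^2&\le\int_Q\hE\, o_\rho(G)^2d\xi+C\rho^{-2}\|\eta-G\|^2\\
&\le4\int_Q\hE\, o_{2\rho}(\eta)^2d\xi+C\rho^{-2}\|\eta-G\|^2 .
\end{align*}
We let $G\to\eta$ and then $\rho\to0$. Since $V''(G)\zeta\to V''(\eta)\zeta$ by dominated convergence, (A) gives the claim.
\end{proof}

\section{A compactness theorem}\label{s_comp}
Let $S_\e=S_{D_\e}$, and let $\cS_\e\subset\cX_\e$ be the space of fields with values in $S_\e$. We show that its limit is
$$
\cS=\big\{J\nabla v+\chi:\ v\in H^1_0(D),\ \chi\in L^2(D;\Yp)\big\}\subset\cX,
$$
where all functions are extended by zero.

\begin{theorem}[compactness theorem]\label{comp}
Let $\psi_\e$ be $B$-dependent functions vanishing outside $D_\e$, with $\|\gc\psi_\e\|_\e\le C$. Then every sequence $\e\to0$ has a subsequence along which $\gc\psi_\e\rightharpoonup J\nabla v+\chi\in\cS$ and
\begin{equation}\label{heights}
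\e^{d+1}\,\EE\sum_xf(\e x)\psi_\e(x)\to\theta\int fv\,d\xi\qquad\hbox{for all }f\in C_c(\rr^d).
\end{equation}
\end{theorem}

We begin with two consequences of coerciveness. We write $\bar\psi=\psi\circ\pi$ and $r=d/(d-1)\le2$.

\begin{proposition}\label{ext}
For $z\in\rr^d$ and $\chi\in\Yp$ we have
\begin{equation}\label{nondeg}
|z|\le C\|Jz+\chi\| .
\end{equation}
For all $\psi$ vanishing outside $D_\e$ we have
\begin{equation}\label{sobolev}
\Big(\e^d\sum_x|\e\bar\psi(x)|^r\Big)^{1/r}+\e^d\sum_{x,i}|\bar\psi(x+e_i)-\bar\psi(x)|\le C\Big(\e^d\sum_x|\gc\psi(x)|^2\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove \eqref{nondeg} for $\chi=\gc a$. Let $\psi(x)=z\cdot x+a(\tau_x\ho)$. Summing along $\gamma_{0,i}$ and using stationarity and \eqref{congestion}, we get
$$
\hE|\bar\psi(e_i)-\bar\psi(0)|\le\hE\sum_yn(0,y)|\psi(y)-\psi(0)|\le C\|Jz+\gc a\|.
$$
Moreover, $\bar\psi(e_i)-\bar\psi(0)=z_i+b\circ\tau_{e_i}-b$ with $b=\bar\psi(0)$. An integrable difference $b\circ\tau_{e_i}-b$ has mean zero, as is seen by truncating $b$. This proves \eqref{nondeg}.

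Let now $\psi$ vanish outside $D_\e$. The sum of the increments of $\bar\psi$ is at most $\sum_{x,y}n(x,y)|\psi(y)-\psi(x)|$, where only bonds with an endpoint in $D_\e$ contribute. The sum of $n^2/c$ over these bonds is at most $C\e^{-d}$, by \eqref{congestion} and \eqref{ergodic}. The Cauchy--Schwarz inequality then bounds the second term in \eqref{sobolev}. By stationarity $\bE\,\#\pi^{-1}(0)=1$, so $\bar\psi$ has finite support. The first term is therefore bounded by $C$ times the second, by the $\ell^1$ Sobolev inequality on $\ZZ^d$.
\end{proof}

By \eqref{nondeg} the space $\cS$ is closed, and $v$ and $\chi$ are bounded linear functions of $J\nabla v+\chi$.

\begin{proof}[Proof of Theorem \ref{comp}]
We first suppose that $|\e\psi_\e|\le K$. Passing to a subsequence, $\gc\psi_\e\rightharpoonup\eta$, and the functions $\xi\mapsto\e\,\EE\bar\psi_\e(\lfloor\xi/\e\rfloor)$ converge weakly$^*$ in $L^\infty(\rr^d)$ to some $v$. We claim that, for each of the integrable variables $a$ used below and all $\varphi\in C_c(\rr^d)$,
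\begin{equation}\label{average}
\e^d\,\EE\sum_x\e\bar\psi_\e(x)\,\varphi(\e x)\,a(\tau_x\ho)\to\hE a\int v\varphi\,d\xi .
\end{equation}
This is clear for constant $a$. If $a=b\circ\tau_{e_i}-b$ with $b$ bounded, a summation by parts and \eqref{sobolev} show that the left-hand side tends to $0$. By ergodicity such variables and the constants span a dense subspace of $L^1$. We fix a sequence in this subspace converging to $a$, and control the errors by $K$ and \eqref{ergodic}. This gives \eqref{average}. Since $\psi_\e=\one_\cC\bar\psi_\e$, the choice $a=\one_{0\in\cC}$ proves \eqref{heights}, and shows that $v=0$ outside $\overline D$. Testing with local fields, we see that also $\eta=0$ there.

Let $q\in\cD\cap\Yp^\perp$ and set $j(x,x+y)=\sqrt{c(x,x+y)}\,q_y(\tau_x\ho)$. By \eqref{moment}, $\hE\sum_y|y||j(0,y)|<+\infty$. Orthogonality to all $\gc a$ means that $\sum_{x'}(j(x',x)-j(x,x'))=0$ for every $x$. We multiply this identity by $\varphi(\e x)\psi_\e(x)$, with $\varphi\in C_c^\infty(\rr^d)$, and sum over $x$. We obtain
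\begin{align*}
\langle\gc\psi_\e,(\varphi q)^\e\rangle_\e&=-\e^d\,\EE\sum_x\psi_\e(x)\sum_yj(x-y,x)\big(\varphi(\e x)-\varphi(\e x-\e y)\big)\\
&=-\e^d\,\EE\sum_x\e\bar\psi_\e(x)\,a(\tau_x\ho)\cdot\nabla\varphi(\e x)+o(1),
\end{align*}
where $a=\sum_yj(-y,0)\,y$ vanishes if $0\notin\cC$. Indeed, in the Taylor remainder the terms with $|y|\le R$ contribute $O(\e)$, and the others contribute in the limit at most $CK\,\hE\sum_{|y|>R}|y||j(0,y)|$. Since $\hE a\cdot z=\langle Jz,q\rangle$, formula \eqref{average} yields
$$
\int\varphi\,\langle\eta,q\rangle\,d\xi=-\int v\,\langle J\nabla\varphi,q\rangle\,d\xi .
$$
By density this holds for all $q\in\Yp^\perp$. By \eqref{nondeg} there are $q^i\in\Yp^\perp$ with $\langle Jz,q^i\rangle=z_i$ for all $z$. Hence $\partial_iv=\langle\eta,q^i\rangle\in L^2(\rr^d)$, and $v\in H^1_0(D)$ because $\partial D$ is Lipschitz. The same identity now shows that $\eta-J\nabla v$ takes values in $\Yp$.

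In the general case let $\psi^K_\e$ be the truncation of $\psi_\e$ at $\pm K/\e$, with $K\in\mathbb N$. Along a subsequence, $\gc\psi_\e\rightharpoonup\eta$ and $\gc\psi_\e^K\rightharpoonup\eta_K\in\cS$ for all $K$, and the $\eta_K$ are bounded. By \eqref{sobolev},
$$
\e^d\,\EE\,\#\{\psi_\e\ne\psi_\e^K\}\le CK^{-r},\qquad \e^{d+1}\,\EE\sum_x|\psi_\e-\psi^K_\e|\le CK^{1-r}.
$$
The first estimate gives $|\langle\eta-\eta_K,G\rangle|\le C_GK^{-r/2}$ for step fields $G$ with local coefficients. Thus $\eta_K$ converges weakly to $\eta$, and $\eta\in\cS$. The second estimate allows us to let $K\to+\infty$ in \eqref{heights}.
\end{proof}

Let $P_\e$ and $P$ be the orthogonal projections onto $\cS_\e$ and $\cS$. For $f\in C(\overline D)$ we define $k_\e(f)\in S_\e$ and $k(f)\in\cS$ by
$$
k_\e(f)\cdot\gc\psi=\e\sum_xf(\e x)\psi(x),\qquad\langle k(f),J\nabla v+\chi\rangle=\theta\int_Dfv\,d\xi ,
$$
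where $\psi$ is any function vanishing outside $D_\e$. By \eqref{sobolev},
\begin{equation}\label{kbound}
\|k_\e(f)\|_\e\le C\|f\|_\infty .
\end{equation}
Finally, given an orthonormal basis $(Y_j)$ of $S_\e$, we set $W_{\e,s}=\sum_j(Y_j\cdot B_s)Y_j$, where the series $Y_j\cdot B_s$ converge in $L^2$. This is a standard Brownian motion in $S_\e$. Its endpoint $W_\e=W_{\e,1}$ is the gradient of the Gaussian free field of the network.

\begin{proposition}\label{linear}
{\rm(a)} We have $\gc g_\e\to J\nabla g$, and every element of $\cS$ is a strong limit of elements of $\cS_\e$.

{\rm(b)} If $\eta_\e\to\eta$ then $P_\e\eta_\e\to P\eta$. If $f_\e\to f$ uniformly then $k_\e(f_\e)\to k(f)$.

{\rm(c)} There is $W\in\Yp$, independent of $D$, such that $\EE W=0$ and $W_\e\to\one_DW$.
\end{proposition}

\begin{proof}
(a) We have
$$
\|\gc g_\e-(J\nabla g)^\e\|^2_\e=\e^d\sum_{x,y}c(x,x+y)\big(g_\e(x+y)-g_\e(x)-\nabla g(\e x)\cdot y\big)^2,
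$$
and only bonds with an endpoint in the support of $g_\e$ or of $\nabla g(\e\,\cdot)$ contribute. The sum over $|y|\le R$ tends to $0$. In the limit the remaining sum is at most $C\,\bE\sum_{|y|>R}c(0,y)|y|^2$. This proves the first claim. If $\varphi\in C_c^\infty(D)$ and $\gc a\in\cD$, the gradient of $\varphi(\e x)a(\tau_x\ho)$ differs from $(\varphi\gc a)^\e$ by $O(\e)$ in $\cX_\e$. The fields $\varphi\gc a$ and $J\nabla\varphi$ span a dense subspace of $\cS$, and multiplication by $\one_\cC$ does not change gradients. A diagonal argument completes the proof.

(b) A weak limit point of $P_\e\eta_\e$ lies in $\cS$ by Theorem \ref{comp}. Testing with the approximations given by (a), we see that it equals $P\eta$. Moreover, $\|P_\e\eta_\e\|_\e^2=\langle P_\e\eta_\e,\eta_\e\rangle_\e\to\|P\eta\|^2$. By \eqref{heights}, $\langle k_\e(f),\zeta_\e\rangle_\e\to\langle k(f),\zeta\rangle$ whenever $\zeta_\e\in\cS_\e$ and $\zeta_\e\rightharpoonup\zeta$. So the same argument gives $k_\e(f)\to k(f)$, and we conclude by \eqref{kbound}.

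(c) We first estimate the contribution of long bonds. Let $m_A(x,y)$ be the diagonal entry of the projection onto $S_A$ at the coordinate $y$ of the site $x$. It increases with $A$ to a stationary limit $m(x,y)$. With $Q_n=\{-n,\dots,n\}^d$ we have
$$
\#Q_n\;\bE\sum_ym_{Q_n}(0,y)=\bE\sum_{x\in Q_n}\sum_ym_{x+Q_n}(x,y)\le\bE\dim S_{Q_{2n}}\le2^d\,\#Q_n .
$$
Hence $\bE\sum_ym(0,y)\le2^d$. Let $\varphi\in C_c(\rr^d)$ equal $1$ near $\overline D$. For small $\e$ the difference $W_\e-P_\e(\varphi B^R)^\e$ is the projection of the noise carried by the coordinates $|y|>R$. Since $m_{D_\e}(x,y)=0$ unless $x$ or $x+y$ is in $D_\e$, we get
$$
\limsup_{\e\to0}\|W_\e-P_\e(\varphi B^R)^\e\|_\e^2=\limsup_{\e\to0}\e^d\sum_x\sum_{|y|>R}m_{D_\e}(x,y)\le2|D|\,\bE\sum_{|y|>R}m(0,y).
$$
Let $W^R$ be the projection of $B^R$ onto $\Yp$. The orthogonal projection $\EE$ preserves $\Yp$, so $\EE W^R=0$. Thus $B^R-W^R$ is orthogonal both to $\Yp$ and to all $Jz$, which means that $P(\varphi B^R)=\one_DW^R$. The claim follows from (b) and (A), with $W=\lim_RW^R$.
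\end{proof}

\section{A Polyak--\L ojasiewicz inequality}\label{s_PL}
In this section $S$ is a finite-dimensional Euclidean space, $W_s$ is a standard Brownian motion in $S$ for the filtration of $B$, and $\|\cdot\|$ is the norm of $L^2(dB;S)$. We consider $\Phi\in C^2(S)$ with $\|\Phi''\|\le\Lambda$. We suppose that for all $a\ge0$ and $k\in S$ the density $\exp(-\Phi(y)-\frac a2|y|^2+k\cdot y)$ can be normalized, and has covariance at most $C_0\Id$. Let $\mu$ be the probability measure proportional to $e^{-\Phi}$. We set $U(y)=\frac12|y|^2-\Phi(y)$ and
$$
\cI(w)=\tfrac12\|w\|^2-\EE\, U(W_1+Tw),\qquad w\in L^2(dB;S).
$$
With $Y=W_1+Tw$, the gradient of $\cI$ and its Gateaux derivative are
$$
\cI'(w)=w-TU'(Y),\qquad\cI''(w)=\Id-TU''(Y)T .
$$
The operators $\cI''(w)$ are self-adjoint, bounded by $\Lambda+2$, and strongly continuous in $w$.

\begin{theorem}\label{PL}
The functional $\cI$ has a minimizer $w^*$. The variable $W_1+Tw^*$ has law $\mu$, and $\cI(w^*)=-\log\EE e^{U(W_1)}$. There is $\kappa>0$, depending only on $\Lambda$ and $C_0$, such that for all $w$
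\begin{equation}\label{ePL}
\kappa\|w-w^*\|^2\le2\big(\cI(w)-\cI(w^*)\big)\le\kappa^{-1}\|\cI'(w)\|^2 .
\end{equation}
\end{theorem}

The description of the minimum is classical \cite{Fo,BD,Le}, and the control of the optimal drift by covariances is familiar from \cite{BBD,MS}. The point for us is the dimension-free estimate \eqref{ePL}. Inequalities of this type for feedback controls, under other assumptions, are studied in \cite{ZL}.

\begin{proof}
Let $\Psi(s,y)=\log\EE e^{U(y+W_1-W_s)}$ and $b=\nabla\Psi$. For $t=1-s>0$ let $\nu$ be the probability measure proportional to $\exp(U(x)-|x-y|^2/2t)\,dx$. It is of the form considered above, with $a=1/t-1$. Differentiating in $y$, before and after the change of variables $x\mapsto x+y$, we find
$$
\nabla b=t^{-2}\Cov_\nu(x)-t^{-1}\Id=\nu[U'']+\Cov_\nu(U').
$$
Let $q=\Lambda+1$. If $t\ge1/(2q)$, the first expression has norm at most $L=4q^2C_0+2q$. If $t<1/(2q)$, then by \eqref{BL} the second has norm at most $q+q^2/(t^{-1}-q)\le2q$. So $b$ is $L$-Lipschitz in $y$. By dominated convergence $\Psi$ and $b$ are continuous on $[0,1]\times S$, with final values $U$ and $U'$. For $0<s<1$ they are smooth, and $e^\Psi$ solves the backward heat equation.

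For a progressively measurable $u$ with $\|u\|_*^2=\int_0^1\|u_s\|^2ds<+\infty$ we set
$$
Y_s=W_s+\int_0^su_t\,dt,\qquad\delta_s=u_s-b(s,Y_s),\qquad G_s=u_s-\EE_sU'(Y_1).
$$
We apply It\^o's formula to $\Psi(s,Y_s)$ and to $b(s,Y_s)$. The stochastic integrals are martingales because $b$ is Lipschitz, and we obtain
\begin{align}
\tfrac12\|u\|_*^2-\EE U(Y_1)&=-\Psi(0,0)+\tfrac12\|\delta\|_*^2,\label{ito1}\\
\delta_s&=G_s+\EE_s\int_s^1\nabla b(t,Y_t)\,\delta_t\,dt .\label{ito2}
\end{align}
Let $Y^*$ solve $dY^*_s=b(s,Y^*_s)\,ds+dW_s$ with $Y^*_0=0$, and let $u^*_s=b(s,Y_s^*)$. By Girsanov's theorem, after weighting by $e^{U(W_1)-\Psi(0,0)}$ the process $W$ is a weak solution of the same equation. By uniqueness in law, $Y_1^*$ has law $\mu$. For $u^*$ we have $\delta=0$, so \eqref{ito2} gives $u^*_s=\EE_sU'(Y_1^*)$.

For general $u$ we have
$$
\|\delta_s\|\le\|G_s\|+L\int_s^1\|\delta_t\|\,dt,\qquad\|u_s-u^*_s\|\le\|\delta_s\|+L\int_0^s\|u_t-u^*_t\|\,dt .
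$$
Gronwall's lemma and Young's inequality for convolutions then yield
\begin{equation}\label{gronwall}
\|\delta\|_*\le e^L\|G\|_*,\qquad\|u-u^*\|_*\le e^L\|\delta\|_* .
\end{equation}

Let now $w=T\rho$, and choose $u_s=\EE_s\rho$. By \eqref{T} the map $w\mapsto u$ is a linear isometry, and $Y_1=W_1+Tw$. This isometry sends $w^*=TU'(Y_1^*)$ to $u^*$, and $\cI'(w)=T(\rho-U'(Y_1))$ to $G$. So \eqref{ito1} and \eqref{gronwall} give the value of $\cI(w^*)$, and also \eqref{ePL} with $\kappa=e^{-2L}$. The inequality extends to all $w$ because $T$ has dense range.
\end{proof}

\begin{corollary}\label{descent}
Let $\alpha=1/(\Lambda+2)$, $w^0=0$ and $w^{n+1}=w^n-\alpha\cI'(w^n)$. Then
\begin{equation}\label{rate}
\|w^n-w^*\|^2\le\kappa^{-2}(1-\alpha\kappa)^n\|\cI'(0)\|^2 .
\end{equation}
Moreover, $\cI''(w^*)\ge\kappa\Id$, and for all $k\in S$
\begin{equation}\label{variance}
\Var_\mu(k\cdot y)=\langle k,\cI''(w^*)^{-1}k\rangle .
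\end{equation}
\end{corollary}

\begin{proof}
The first claim is Polyak's argument \cite{Po}. Since $\cI'$ is $\alpha^{-1}$-Lipschitz, each step lowers $\cI$ by at least $\frac\alpha2\|\cI'(w^n)\|^2\ge\alpha\kappa(\cI(w^n)-\cI(w^*))$. Together with \eqref{ePL} this gives \eqref{rate}. The lower bound on $A=\cI''(w^*)$ follows by expanding \eqref{ePL} at $w^*$.

The function $\Phi(y)-t\,k\cdot y$ satisfies the same assumptions as $\Phi$, and its functional is $\cI(w)-t\langle k,w\rangle$. Its minimizer $w_t$ satisfies $\cI'(w_t)=tk$, so $\zeta_t=(w_t-w^*)/t$ is bounded by \eqref{ePL}. We have $A_t\zeta_t=k$, where $A_t$ is the average of $\cI''$ on the segment from $w^*$ to $w_t$. These operators are self-adjoint and converge strongly to $A$, so
$$
\langle k,A^{-1}k\rangle=\langle\zeta_t,A_tA^{-1}k\rangle=\langle\zeta_t,k\rangle+o(1)\qquad\hbox{as }t\to0 .
$$
Finally, $\langle k,w_t\rangle$ is the mean of $k\cdot y$ under the tilted measure. Its derivative at $t=0$ is the variance in \eqref{variance}.
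\end{proof}

\section{Definition of the surface tension}\label{s_sigma}
Let $W$ be given by Proposition \ref{linear}. For $z\in\rr^d$ and $\chi\in\Yp$ we set
$$
I(z,\chi)=\tfrac12\|\chi\|^2-\tfrac12\|W+T\chi\|^2+\hE\, V(Jz+W+T\chi).
$$
The gradient of $I$ is Lipschitz. Its Gateaux derivative $I''$ is bounded, self-adjoint and strongly continuous.

\begin{definition}[surface tension]\label{defsigma}
We set $\displaystyle\sigma(z)=\inf_{\chi\in\Yp}I(z,\chi)$.
\end{definition}

\begin{theorem}\label{sigma}
The infimum is attained at a unique point $\chi_z$, which is a Lipschitz function of $z$. The function $\sigma$ is of class $C^2$, and $C^{-1}\Id\le\nabla^2\sigma\le C\Id$. For all $z,p\in\rr^d$,
\begin{equation}\label{hessian}
\nabla^2\sigma(z)p\cdot p=\min_{\chi\in\Yp}\big\langle I''(z,\chi_z)(p,\chi),(p,\chi)\big\rangle .
\end{equation}
\end{theorem}

Since $I$ need not be convex, we derive these properties from the finite systems. Let $F_\e\to F$ uniformly. We apply Section \ref{s_PL} with
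$$
S=S_\e,\qquad W_s=W_{\e,s},\qquad\Phi(Y)=H(\gc g_\e+Y)-k_\e(F_\e)\cdot Y .
$$
Then $\mu$ is the law of $\gc(\phi-g_\e)$ under the Gibbs measure with force $F_\e$. After multiplication by $\e^d$ the functional becomes
$$
\cI_\e(w)=\tfrac12\|w\|_\e^2-\tfrac12\|Y\|_\e^2+\e^d\,\EE H(\gc g_\e+Y)-\langle k_\e(F_\e),w\rangle_\e,\qquad Y=W_\e+Tw,\quad w\in\cS_\e .
$$
Estimates \eqref{ePL} and \eqref{rate} hold for it in the norm $\|\cdot\|_\e$, with the same constants. We denote its minimizer by $w_\e^*$. The limit functional is
$$
\cI_0(w)=\tfrac12\|w\|^2-\tfrac12\|Y\|^2+\int\hE V(J\nabla g+Y)\,d\xi-\langle k(F),w\rangle,\qquad Y=\one_DW+Tw,\quad w\in\cS .
$$
Since $TJ=J$ and $\EE W=0$, we have $\langle Jz,W+T\chi\rangle=\langle Jz,\chi\rangle$. Therefore
\begin{equation}\label{split}
\cI_0(J\nabla v+\chi)=\int_D\big(I(\nabla g+\nabla v,\chi)-\theta Fv\big)\,d\xi+\int_{\rr^d\setminus D}\bE V(J\nabla g)\,d\xi .
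\end{equation}

\begin{proposition}\label{minimizers}
The functional $\cI_0$ has a unique minimizer $w^*$. It satisfies \eqref{ePL} and \eqref{rate}, and $\cI_0''(w^*)\ge\kappa\Id$. Moreover, $w^*_\e\to w^*$, $\cI_\e(w_\e^*)\to\cI_0(w^*)$, and for all $f\in C(\overline D)$
\begin{equation}\label{inverse}
\cI_\e''(w_\e^*)^{-1}k_\e(f)\to\cI_0''(w^*)^{-1}k(f).
\end{equation}
\end{proposition}

\begin{proof}
We have
\begin{align*}
\cI_\e'(w)&=w+T\big(P_\e V'(\gc g_\e+Y)-Y\big)-k_\e(F_\e),\\
\cI''_\e(w)&=\Id+T\big(P_\e V''(\gc g_\e+Y)-\Id\big)T,
\end{align*}
and the corresponding formulas hold for $\cI_0$. By Lemma \ref{local} and Proposition \ref{linear}, if $w_\e,\zeta_\e\in\cS_\e$ converge strongly to $w,\zeta$, then
\begin{equation}\label{continuous}
\cI_\e(w_\e)\to\cI_0(w),\qquad\cI_\e'(w_\e)\to\cI_0'(w),\qquad\cI_\e''(w_\e)\zeta_\e\to\cI_0''(w)\zeta .
\end{equation}
By induction, the $n$-th iterate of the descent for $\cI_\e$ converges strongly to the $n$-th iterate for $\cI_0$. By \eqref{rate} and (A), $w_\e^*$ converges strongly to some $w^*\in\cS$, and \eqref{rate} holds in the limit. Every $w\in\cS$ is a strong limit of elements of $\cS_\e$, so \eqref{ePL} passes to the limit too. Hence $w^*$ is the unique minimizer, and $\cI_0''(w^*)\ge\kappa\Id$.

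Finally, if $\kappa\Id\le A\le\alpha^{-1}\Id$ then $A^{-1}=\alpha\sum_n(\Id-\alpha A)^n$, and the series converges uniformly in $A$. Thus \eqref{inverse} follows from \eqref{continuous} and (A).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sigma}]
We take for $D$ the unit cube, and choose $F=0$ and $g(\xi)=z\cdot\xi$ on $\overline D$. Since $\int_D\nabla v\,d\xi=0$ for $v\in H^1_0(D)$, formula \eqref{split} gives
$$
\cI_0'(\one_D\chi)=\one_D\,I_\chi(z,\chi)\qquad\hbox{for all }\chi\in\Yp,
$$
where subscripts denote partial derivatives. The descent therefore stays among the fields that are constant in $D$, and $w^*=\one_D\chi_z$ for some $\chi_z$. Restricting \eqref{ePL} to these fields, we see that $\chi_z$ is the unique minimizer of $I(z,\cdot)$, and that
$$
\kappa\|\chi-\chi_z\|\le\|I_\chi(z,\chi)\|,\qquad I_{\chi\chi}(z,\chi_z)\ge\kappa\Id .
$$
The choice $\chi=\chi_{z'}$ gives $\|\chi_{z'}-\chi_z\|\le C|z'-z|$. As $I_\chi(z,\chi_z)=0$, it follows that $\nabla\sigma(z)=I_z(z,\chi_z)$.

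The quotients $(\chi_{z+tp}-\chi_z)/t$ are bounded. The averages of $I''$ on the segments from $(z,\chi_z)$ to $(z+tp,\chi_{z+tp})$ are self-adjoint and converge strongly as $t\to0$. Hence each weak limit point $\dot\chi$ of the quotients solves $I_{\chi z}p+I_{\chi\chi}\dot\chi=0$, which determines it. For the same reason
$$
\partial_p\nabla\sigma(z)=\big(I_{zz}-I_{z\chi}I_{\chi\chi}^{-1}I_{\chi z}\big)p,
$$
with all derivatives evaluated at $(z,\chi_z)$. The right-hand side is bounded. It is continuous in $z$, because inversion is strongly continuous on operators bounded below by $\kappa\Id$. This proves that $\sigma\in C^2$, and gives the upper bound and \eqref{hessian}.

For $v\in H^1_0(D)$ let $w=J\nabla v+\chi$, where $\chi(\xi)$ is the minimizer in \eqref{hessian} for $p=\nabla v(\xi)$. By \eqref{split} and \eqref{nondeg},
$$
\int_D\nabla^2\sigma(z)\nabla v\cdot\nabla v\,d\xi=\langle\cI_0''(w^*)w,w\rangle\ge\kappa\|w\|^2\ge C^{-1}\int_D|\nabla v|^2d\xi .
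$$
We take $v=n^{-1}\varphi(\xi)\sin(n\,p\cdot\xi)$ with $\varphi\in C_c^\infty(D)$ and let $n\to+\infty$. This gives the lower bound.
\end{proof}

\section{Homogenization}\label{s_hom}
We can now describe the Gibbs measures \eqref{gibbs}. The {\em fluctuation field} is the random distribution
$$
X_\e(f)=\e^{1+d/2}\sum_{x\in D_\e}f(\e x)\big(\phi(x)-\mu_\e[\phi(x)]\big).
$$

\begin{theorem}\label{main}
Assume that \eqref{moment} and \eqref{V} hold, that the network is coercive, and that $V$ has bounded susceptibility. For almost every $\omega$ the following holds for all bounded Lipschitz open sets $D$, all $g\in C_c^1(\rr^d)$ and all $F,f\in C(\overline D)$. Let $u$ be the minimizer in $g+H_0^1(D)$ of
$$
\mathcal F(u)=\int_D\big(\sigma(\nabla u)-\theta Fu\big)\,d\xi .
$$
\begin{itemize}
\item[\rm(i)] The free energy converges: $-\e^d\log(Z_\e/Z^0_\e)\to\mathcal F(u)$.
\item[\rm(ii)] The profile converges: $\e^{d+1}\sum_{x\in D_\e}f(\e x)\phi(x)\to\theta\int_Dfu\,d\xi$ in mean square under $\mu_\e$.
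\item[\rm(iii)] For every $s>d/2$ the field $X_\e$ converges in law in $H^{-s}(\rr^d)$ to the centred Gaussian field with variance
$$
\mathcal Q(f)=\theta^2\int_Df\,\mathcal L_u^{-1}f\,d\xi,
$$
where $\mathcal L_u$ is the operator \eqref{operator} with zero boundary conditions on $\partial D$. Moreover,
\begin{equation}\label{laplace}
t_\e^{-2}\log\mu_\e\big[e^{t_\e X_\e(f)}\big]\to\tfrac12\mathcal Q(f)\qquad\hbox{whenever }t_\e\ne0\hbox{ and }\e^{d/2}t_\e\to0 .
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{split} and Theorem \ref{sigma}, the minimizer of $\cI_0$ is
$$
w^*=J\nabla(u-g)+\one_D\,\chi_{\nabla u}.
$$
By Theorem \ref{PL}, applied with $F_\e=F$,
$$
-\e^d\log\frac{Z_\e}{Z_\e^0}=\cI_\e(w_\e^*)-\e^d\sum_{\e x\notin D}V(\tau_x\omega,\gc g_\e(x))-\e^d\sum_{x\in D_\e}F(\e x)g(\e x).
$$
Restriction to the sites with $\e x\notin D$ preserves strong convergence, because $|\partial D|=0$. So by Lemma \ref{local} and \eqref{ergodic} the last two sums, with their factors $\e^d$, tend to $\int_{\rr^d\setminus D}\bE V(J\nabla g)\,d\xi$ and $\theta\int_DFg\,d\xi$. Proposition \ref{minimizers} and \eqref{split} now give (i).

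We next compute the variance of $X_\e(f)$ under the Gibbs measure with a force $F_\e$ that converges uniformly to $F$. By \eqref{variance} and \eqref{kbound},
\begin{equation}\label{varbound}
\Var_{F_\e}X_\e(f)=\langle k_\e(f),\cI_\e''(w_\e^*)^{-1}k_\e(f)\rangle_\e\le C\|f\|_\infty^2,
\end{equation}
with $C$ independent of $F_\e$. By \eqref{inverse} this variance converges to
$$
\langle k(f),\cI_0''(w^*)^{-1}k(f)\rangle=\max_{w\in\cS}\Big\{2\langle k(f),w\rangle-\langle\cI_0''(w^*)w,w\rangle\Big\}.
$$
We write $w=J\nabla v+\chi$ and maximize first in $\chi$, at each point $\xi$. By \eqref{split} and \eqref{hessian} we obtain
\begin{equation}\label{varlimit}
\lim_{\e\to0}\Var_{F_\e}X_\e(f)=\max_{v\in H_0^1(D)}\int_D\big(2\theta fv-\nabla^2\sigma(\nabla u)\nabla v\cdot\nabla v\big)\,d\xi=\mathcal Q(f).
\end{equation}

The mean of the variable in (ii) is $\e^d\sum_{x\in D_\e}f(\e x)g(\e x)+\langle k_\e(f),w_\e^*\rangle_\e$, which tends to $\theta\int_Dfu\,d\xi$. Its variance is $O(\e^d)$ by \eqref{varbound}. This proves (ii).

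Weighting $\mu_\e$ by $e^{tX_\e(f)}$ amounts to replacing $F$ by $F+t\e^{d/2}f$. Taylor's formula therefore gives
$$
t_\e^{-2}\log\mu_\e\big[e^{t_\e X_\e(f)}\big]=\int_0^1(1-\rho)\Var_{F+\rho t_\e\e^{d/2}f}X_\e(f)\,d\rho .
$$
Hence \eqref{laplace} follows from \eqref{varbound}, \eqref{varlimit} and dominated convergence. Taking $t_\e$ constant, we see that $X_\e(f)$ converges in law to a centred Gaussian variable of variance $\mathcal Q(f)$. By linearity in $f$ all finite-dimensional distributions converge.

Finally, we apply \eqref{varbound} to the real and imaginary parts of $e^{ip\cdot\xi}$ and integrate against $(1+|p|^2)^{-s'}dp$. This bounds $\mu_\e[\|X_\e\|^2_{H^{-s'}}]$ for every $s'>d/2$. All the $X_\e$ are supported in $\overline D$, so by Rellich's theorem their laws are tight in $H^{-s}(\rr^d)$ for $s>s'$.
\end{proof}

\begin{remark}\rm
If $F=0$ and $g(\xi)=z\cdot\xi$ near $\overline D$, then $u=g$ and (i) becomes
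$$
\sigma(z)=-\lim_{\e\to0}\frac{\e^d}{|D|}\log\frac{Z_\e}{Z_\e^0}.
$$
Thus $\sigma$ is the quenched surface tension in the usual sense, up to a normalization independent of $z$. The limit field then has the constant stiffness $\nabla^2\sigma(z)$. If $V(\omega,\cdot)$ is even and $g=F=0$, then $\mu_\e[\phi]=0$, and (iii) is a limit theorem for the field itself.
\end{remark}

\section{Percolation clusters}\label{s_perc}
In this section the ergodic system $\Omega$ carries a stationary supercritical Bernoulli bond percolation on $\ZZ^d$, possibly together with further randomness. We suppose that $c(x,y)>0$ exactly when $\{x,y\}$ is an open edge of the infinite cluster, so that this cluster is $\cC$.

\begin{proposition}\label{perc}
If $\bE[c(0,e_i)^{-1-\delta};\,c(0,e_i)>0]<+\infty$ for some $\delta>0$ and all $i$, then the network is coercive.
\end{proposition}

\begin{proof}
We use two known estimates. First,
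$$
\mathbf P\big(\operatorname{dist}(0,\cC)>n\big)\le Ce^{-n/C}.
$$
This follows from percolation in slabs if $d\ge3$, and from duality if $d=2$; see \cite{Gr}. Second, by \cite[Theorem 1.1]{AP} there is $\rho$ such that the graph distance $d_\cC$ satisfies
$$
\mathbf P\big(x,y\in\cC,\ d_\cC(x,y)>\rho|x-y|\big)\le Ce^{-|x-y|/C}.
$$

Let $\pi(x)$ be a point of $\cC$ nearest to $x$, and let $\gamma_{x,i}$ be a shortest path from $\pi(x)$ to $\pi(x+e_i)$. Ties are broken by a translation-invariant rule. Outside an event of probability $Ce^{-n/C}$, the points $\pi(0)$ and $\pi(e_i)$ lie within distance $n$ of $0$, and $\pi(3ne_1)$ lies within distance $n$ of $3ne_1$. By a union bound, outside another such event the first two points are joined to the third by paths of length at most $5\rho n$. Hence $R_{x,i}=\max_{x'\in\gamma_{x,i}}|x'-x|$ has an exponential tail. Since
$$
n(0,y)\le\sum_{x,i}\one_{\{R_{x,i}\ge|x|\}},
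$$
Minkowski's inequality shows that $n(0,y)$ has moments of all orders. H\"older's inequality gives \eqref{congestion}.
\end{proof}

By Remark \ref{examples}, Theorem \ref{main} therefore applies to \eqref{model1} on the cluster, for integrable conductances satisfying this condition.

We turn to non-convex potentials. For $|y|=1$ let $v(\omega,y,\cdot)\in C^2(\rr)$ be measurable in $\omega$. We suppose that, for some constants $0<\lambda\le\Lambda$ and $M\ge0$,
\begin{equation}\label{nonconvex}
v(0)=v'(0)=0,\qquad|v''|\le\Lambda,\qquad\int_\rr\big(\lambda-v''(t)\big)_+dt\le M .
\end{equation}
Uniformly convex potentials correspond to $M=0$. Double wells such as $\frac12t^2+K(e^{-t^2}-1)$ with $K>\frac12$ are also allowed.

\begin{theorem}\label{cluster}
Assume \eqref{nonconvex}, and let $\beta>0$ satisfy $48\sqrt{d\beta}\,\Lambda M\le\lambda^{3/2}$. Then the conclusions of Theorems \ref{sigma} and \ref{main} hold for the Hamiltonian
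$$
\beta\sum_{(x,x+y)\text{ \rm bond of }\cC}v\big(\tau_x\omega,y,\phi(x+y)-\phi(x)\big),
$$
in every dimension $d\ge2$ and for every supercritical percolation parameter.
\end{theorem}

\begin{proof}
We take $c=\beta$ on the bonds of $\cC$ and $V(\omega,h)=\beta\sum_{|y|=1}v(\omega,y,h_y/\sqrt\beta)$. By Proposition \ref{perc} it remains to bound the susceptibility. We adapt the Gaussian smoothing argument of Cotar, Deuschel and M\"uller \cite{CDM}.

Let $e^{-\Phi}$ be one of the densities in Definition \ref{suscept}. It is integrable because $v(t)\ge\frac\lambda2t^2-M|t|$. If $a\ge2\Lambda$ then $\Phi''\ge\Lambda\Id$, and \eqref{BL} applies. So let $a<2\Lambda$, in which case $\|\Phi''\|\le3\Lambda$.

Set $s=\lambda/(72\Lambda^2)$. Let $e^{-\Phi_s}$ be the convolution of $e^{-\Phi}$ with the centred Gaussian density of covariance $s\Id$ on $S_A$. Fix $Y_0\in S_A$, and let $\nu$ be the probability measure proportional to $\exp(-\Phi(Y)-|Y-Y_0|^2/2s)$. The Hessian of its potential lies between $(2s)^{-1}\Id$ and $2s^{-1}\Id$. By \eqref{BL},
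\begin{equation}\label{smooth}
\Phi_s''(Y_0)=s^{-1}\Id-s^{-2}\Cov_\nu(Y)\ge\nu\big[\Phi''(\Id+s\Phi'')^{-1}\big]\ge\nu[\Phi'']-18s\Lambda^2\Id=\nu[\Phi'']-\tfrac\lambda4\Id .
\end{equation}

Consider a bond with an endpoint $x\in A$, and condition $\nu$ on the heights at all other sites. Changing the height at $x$ by $t/\sqrt\beta$ changes the coordinate of $Y$ on this bond by $\pm t$, and changes $Y$ by a vector of squared length at most $4dt^2$. Hence this coordinate has a conditional density $e^{-\varphi}$ with $\varphi''\le8d/s$. Comparison with a Gaussian at the minimum point of $\varphi$ gives $e^{-\varphi}\le\sqrt{2d/s}$. By \eqref{nonconvex}, the $\nu$-average of $v''$ on the bond is thus at least
$$
\lambda-\sqrt\beta\,M\sqrt{2d/s}=\lambda-12\Lambda M\sqrt{d\beta/\lambda}\ge\tfrac34\lambda .
$$
The form $\Phi''$ is the restriction to $S_A$ of the diagonal form with entries $v''+a$, so $\nu[\Phi'']\ge\frac34\lambda\Id$. By \eqref{smooth} we obtain $\Phi_s''\ge\frac\lambda2\Id$. By \eqref{BL} the smoothed measure has covariance at most $2\lambda^{-1}\Id$. Convolution increases the covariance, so Definition \ref{suscept} holds with $C_0=2/\lambda$.
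\end{proof}

\end{document}
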